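\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bH}{\mathbb H}
\newcommand{\bS}{\mathbb S}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\BB}{\mathcal B}
\newcommand{\HH}{\mathcal H}
\newcommand{\PML}{\mathcal{PML}}
\newcommand{\ol}{\overline}
\newcommand{\len}{\operatorname{length}}

\begin{document}

\title[Horosphere closures in degenerate 3-manifolds]{Horosphere closures and multiple limit points of degenerate 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{30F40, 57K32, 37D40}

\begin{abstract}
In a hyperbolic 3-manifold without cusps whose ends are all degenerate, no horosphere is closed, and up to the geodesic flow all but countably many are recurrent. For almost every choice of ending laminations there is, up to the flow, exactly one non-dense horosphere closure per end. For a doubly degenerate surface group, the non-horospherical limit set never equals the set of multiple points of the Cannon--Thurston map, and the two sets are almost always disjoint.
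\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In a hyperbolic manifold of finite volume every horosphere is closed or dense, a fact that goes back to Hedlund \cite{He}. Lecuire and Mj \cite{LM} took up the case of a {\bf degenerate} hyperbolic 3-manifold. This is a manifold $M=\bH^3/G$ of infinite volume, where $G<{\rm PSL}_2(\C)$ is finitely generated, has no parabolics, and has limit set $\bS^2$. By Eberlein \cite{Eb}, the stable horosphere $W^{ss}(\gamma)\subset T^1M$ of a geodesic ray $\gamma$ fails to be dense exactly when $\gamma$ is {\bf almost minimizing}, that is, when $t-d(\gamma(0),\gamma(t))$ is bounded. The endpoints of lifts of such rays form the complement $\Lambda_H^c$ of the horospherical limit set $\Lambda_H$.

Theorem 1.1 of \cite{LM} asserts that the horosphere of an almost minimizing ray is recurrent if the ray is thin and properly embedded if it is thick. Theorem 1.3 there asserts that $\Lambda_H^c$ equals the set $\Lambda_m$ of points with more than one preimage under the Cannon--Thurston map. An erratum withdraws the statement on thick rays, leaving its truth open. It also withdraws the inclusion $\Lambda_m\subset\Lambda_H^c$, but retains $\Lambda_H^c\subset\Lambda_m$. We settle these three points, and we find all horosphere closures in almost every degenerate manifold.

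\begin{theorem}\label{main1} (See Section \ref{summary}.)
Let $\gamma$ be an almost minimizing ray in a degenerate hyperbolic 3-manifold $M$.
\begin{enumerate}
\item $W^{ss}(\gamma)$ is not closed and its closure is not minimal. Thus no horosphere of $M$ is properly embedded, and the horospherical foliation has no minimal set.
\item $W^{ss}(\gamma)$ is recurrent if and only if some ray not asymptotic to $\gamma$ has the same Busemann function as $\gamma$.
\item If $\gamma$ is thin, then $\ol{W^{ss}(\gamma)}=\{w\in T^1M:\beta_w\le\beta_\gamma\}$.
\item The rays whose horospheres are not recurrent are thick, and they form at most countably many asymptotic classes.
\end{enumerate}
\end{theorem}

The terms are as follows. A ray is {\bf thick} if the injectivity radius has a positive lower bound along it, and {\bf thin} otherwise. Two rays are {\bf asymptotic} if they have lifts with a common endpoint. The {\bf Busemann function} of $\gamma$ is
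$$\beta_\gamma(x)=\lim_{t\to\infty}\bigl(t-d_M(x,\gamma(t))\bigr)\in\R\cup\{+\infty\},$$
and $\beta_w$ is the Busemann function of the ray $\gamma_w$ with initial vector $w$. Recurrence is recalled in Section \ref{rec}. Thickness does not decide recurrence: both behaviors occur in bounded geometry (Remark \ref{nonrec} and Theorem \ref{thickex}).

For most ending laminations the picture is much simpler. Below, $\PML(S)$ carries its Lebesgue measure class.

\begin{theorem}\label{main2} (See Section \ref{typical}.)
For each closed orientable surface $S$ of genus at least two there is a set of full measure in $\PML(S)$, whose members we call {\bf typical}, with the following property. Let $E$ be an end of a degenerate manifold $M$, with typical ending lamination.
\begin{enumerate}
\item All almost minimizing rays exiting $E$ are thin. Up to additive constants they have the same Busemann function $\beta_E$.
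\item Put $B_E(w)=\lim_{t\to\infty}(\beta_E(\gamma_w(t))-t)$. For each of these rays $\gamma$,
$$\ol{W^{ss}(\gamma)}=\{w\in T^1M: B_E(w)\ge B_E(\dot\gamma(0))\}.$$
\item In the frame bundle, the closure of the horospherical orbit of any frame over $\dot\gamma(0)$ is the full preimage of this set.
\end{enumerate}
If $M$ has $k$ ends, all typical, then in either bundle there are exactly $k+1$ horospherical orbit closures up to the geodesic flow.
\end{theorem}

For the limit sets, the typical behavior is the opposite of the asserted equality. In particular, the inclusion retained in the erratum is false.

\begin{theorem}\label{main3} (See Section \ref{limitset}.)
\begin{enumerate}
\item If a degenerate manifold has an incompressible end, then $\Lambda_m\not\subset\Lambda_H^c$.
\item Let $S$ be closed, orientable and of genus at least two. For almost every pair of ending laminations, the doubly degenerate structure on $S\times\R$ satisfies $\Lambda_m\cap\Lambda_H^c=\emptyset$. So does the infinite cyclic cover of some closed manifold fibering with fiber $S$.
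\end{enumerate}
\end{theorem}

The closest earlier work is that of Farre, Landesberg and Minsky on $\Z$-covers of closed manifolds. In \cite{FLM1} they show that non-dense horospheres there are not closed, and that their closures lie in sets like those of Theorem \ref{main2}(2). They also point out that the proof in \cite{LM} contains errors. In \cite{FLM2} they classify the closures for surfaces by a marked Busemann function. In higher dimensions they treat covers whose minimizing lamination is a multicurve, as in the fibered examples of Rudd \cite{Ru}. In those examples $\Lambda_H^c$ is countable, and so differs from $\Lambda_m$. Recurrence for thin rays is due to Coud\`ene and Maucourant \cite{CM}. Bellis \cite{Be} proved the surface analogues of Proposition \ref{notclosed} and of the first half of Proposition \ref{thin}. On surfaces of infinite type, nontrivial minimal sets do exist \cite{DFLM}.

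Theorems \ref{main2} and \ref{main3}(2) rest on the fibered manifolds built in Section \ref{blocks}. Their minimizing lines cross a Margulis tube at right angles to the short curve, while the ending laminations are sheared along that curve. Ergodicity of the Teichm\"uller flow makes these manifolds appear as geometric limits in almost every end.

In neither theorem can ``almost every'' be replaced by ``every'' (Remarks \ref{nonrec} and \ref{inclusion}). For thick rays in a general end we show that the Busemann function determines the closure, but we give no formula for it. We also leave open whether the number of closures up to the flow is always finite.

\section{Non-dense horospheres}

\noindent{\bf Convention:} $M=\bH^3/G$ is degenerate, $\gamma$ is a ray in $M$, and $r$ is a lift of $\gamma$ with endpoint $\xi$.

\medskip

We use two consequences of tameness \cite{Ag,CG}. First, each end $E\cong S\times[0,\infty)$ is exited by 1-Lipschitz maps $f_n:S_n\to E$ of closed hyperbolic surfaces, homotopic in $E$ to $\partial E$ (see \cite[Theorem 3.1]{LM}). Second, the injectivity radius of $M$ is bounded above \cite{Ca}. This bound passes to geometric limits based in the thick part, so all such limits are non-elementary.

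\subsection{Busemann functions}

Let $\BB$ be the space of Busemann functions on $\bH^3$, with the sign chosen so that they increase towards their centers. The group acts by $gb=b\circ g^{-1}$. Let $b\in\BB$ be the function with $b(r(t))=t$, and put $b^*=\sup_{g\in G}gb$. Then $b^*$ is the lift of $\beta_\gamma$, and it is finite exactly when $\gamma$ is almost minimizing. In that case no nontrivial element of $G$ fixes $\xi$.

The map $\dot r(0)\mapsto b$ is an equivariant fibration $T^1\bH^3\to\BB$ whose fibers are the stable horospheres. Horosphere closures in $T^1M$ therefore correspond to orbit closures $\ol{Gb}$.

For computations, fix the point $o$ with stabilizer ${\rm SU}(2)$. For $v\in\C^2\setminus\{0\}$ and $h\in{\rm SL}_2(\C)$ set $b_v(ho)=-2\log\|h^{-1}v\|$. These are all the elements of $\BB$, and $gb_v=b_{gv}$. Conjugate so that $r(t)=a_to$, where $a_t={\rm diag}(e^{t/2},e^{-t/2})$. Then $b=b_{e_1}$ and
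\begin{equation}\label{coord}
b_v(r(t))-t=-\log\bigl(|v_1|^2+e^{2t}|v_2|^2\bigr).
\end{equation}

\begin{lemma}\label{inf}
If $u$ is $G$-invariant and 1-Lipschitz, then $u(r(t))-t$ decreases to $\inf(u-b^*)$. In particular, if $\gamma$ is almost minimizing, then $b^*(r(t))-t$ decreases to $0$, and $d_M(\gamma(s),\gamma(t))\ge|s-t|-o(1)$ as $s,t\to\infty$.
\end{lemma}

\begin{proof}
By invariance, $\inf(u-b^*)=\inf(u-b)\le u(r(t))-t$. Conversely,
$$u(x)-b(x)=\lim_t\bigl(u(x)+d(x,r(t))-t\bigr)\ge\lim_t\bigl(u(r(t))-t\bigr).$$
For the second statement take $u=b^*$.
\end{proof}

\begin{lemma}\label{conv}
Let $b_n\in\BB$ and $t_n\to\infty$. If $b_n(r(t_n))\ge t_n-o(1)$ and $b_n(r(t_n-1))\le t_n-1+o(1)$, then $b_n\to b$.
\end{lemma}

\begin{proof}
The function $b_n(r(t))-t$ is nonincreasing, so its values at $t_n-1$ and at $t_n$ both tend to $0$. Write $b_n=b_{v_n}$. By \eqref{coord}, $v_{n,2}\to0$ and $|v_{n,1}|\to1$.
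\end{proof}

\begin{prop}\label{order}
Suppose that $b^*$ is finite, and let $b'\in\BB$.
\begin{enumerate}
\item If $b'\in\ol{Gb}$, then $b'^*\le b^*$.
\item If $\inf(b^*-b'^*)=0$, then $b'\in\ol{Gb}$.
\end{enumerate}
Hence $\ol{Gb'}=\ol{Gb}$ if and only if $b'^*=b^*$.
\end{prop}

\begin{proof}
The set $\{b':b'\le b^*\}$ is closed and invariant, which gives (1). For (2), take a ray $r'$ with $b'(r'(t))=t$. By Lemma \ref{inf}, $b^*(r'(t))-t$ decreases to $0$. Choose $b_n\in Gb$ with $b_n(r'(n))\ge n-1/n$. Since $b_n\le b^*$, Lemma \ref{conv} gives $b_n\to b'$.
\end{proof}

\subsection{Recurrent horospheres}\label{rec}

A horosphere is {\bf recurrent} if some sequence of vectors going to infinity in its lift projects to a sequence converging to $\dot\gamma(0)$. Equivalently, $b$ is not isolated in $Gb$. Dense horospheres are recurrent.

\begin{prop}\label{recur}
For an almost minimizing ray the following are equivalent.
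\begin{enumerate}
\item $W^{ss}(\gamma)$ is recurrent.
\item There are $t_n\to\infty$ and $g_n\in G\setminus\{1\}$ with $b(g_nr(t_n))\ge t_n-o(1)$.
\item There is $b'\notin Gb$ with $b'^*=b^*$.
\item There are uncountably many $b'$ with $b'^*=b^*$.
\end{enumerate}
\end{prop}

\begin{proof}
Given (1), choose $g_n\ne1$ with $g_n^{-1}b$ close to $b$ at $r(n)$; this gives (2). Given (2), the functions $g_n^{-1}b$ differ from $b$, and they converge to $b$ by Lemmas \ref{inf} and \ref{conv}. This gives (1).

If (1) holds, then $\ol{Gb}$ is a locally compact space without isolated points. Its points with dense orbit form a dense $G_\delta$, which is uncountable. Proposition \ref{order} gives (4), and (3) follows. If (1) fails, then $b$ is isolated in $\ol{Gb}$, so every dense orbit in $\ol{Gb}$ contains $b$. By Proposition \ref{order}, (3) fails.
\end{proof}

\begin{prop}\label{countable}
Rays with non-recurrent horospheres are thick and form at most countably many asymptotic classes.
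\end{prop}

\begin{proof}
By Proposition \ref{recur}, such a ray has a constant $\delta>0$ with
\begin{equation}\label{gap}
b(gr(t))\le t-\delta\quad\text{for all $g\neq1$ and all large $t$.}
\end{equation}
Thus $d(r(t),gr(t))\ge\delta$ and the ray is thick. Fix $\delta$ and an end $E$. It suffices to show that the almost minimizing rays which exit $E$ and satisfy \eqref{gap} form finitely many classes.

For large $n$ such a ray meets $f_n(S_n)$, say at $f_n(y)$. A loop at $y$ of length less than $\delta$ has image contractible in a small ball, hence in $E$, so the loop is trivial. Thus the injectivity radius at $y$ is at least $\delta/2$. The area of $S_n$ is fixed, so the points with this property are covered by $k=k(\delta,S)$ sets of diameter $\delta/3$.

Among any $k+1$ of our rays there are therefore two, with lifts $r,r'$, such that $d(r(s_n),g_nr'(t_n))\le\delta/3$ for some $g_n\in G$ and increasing sequences $s_n,t_n\to\infty$. Both rays are almost minimizing, so $s_n-t_n$ is bounded, and we may assume that it converges. For large $m>n$,
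$$b(g_mg_n^{-1}r(s_n))\ge s_m-(t_m-t_n)-2\delta/3>s_n-\delta .$$
By \eqref{gap}, $g_m=g_n$. Hence the two rays are asymptotic.
\end{proof}

\subsection{Geometric limits along a ray}

Let $\gamma$ be almost minimizing, and let $G$ act on $\C^2$ through its preimage in ${\rm SL}_2(\C)$. As in \cite{FLM1}, consider the closed semigroup
$$Z=\{z\in\C^*: ze_1\in\ol{Ge_1}\}.$$
A {\bf limit element} is a limit of matrices $a_{t_n}^{-1}g_na_{t_n}$ with $g_n\in G$ and $t_n\to\infty$.

\begin{lemma}\label{entries}
The diagonal entries of a limit element have modulus at least $1$ and belong to $Z$.
\end{lemma}

\begin{proof}
The conjugation preserves the diagonal and multiplies the lower left entry by $e^{t_n}$. So $g_ne_1\to ze_1$, where $z$ is the upper left entry of the limit. By \eqref{coord}, $-2\log|z|\le b^*(r(t))-t$ for every $t$, and Lemma \ref{inf} gives $|z|\ge1$. For the other entry use $g_n^{-1}$.
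\end{proof}

\begin{prop}\label{notclosed}
$Z$ contains a number of modulus greater than $1$.
\end{prop}

\begin{proof}
Margulis tubes are compact, so $\gamma$ lies in the thick part at some times $t_n\to\infty$. A geometric limit of the groups $a_{t_n}^{-1}Ga_{t_n}$ is non-elementary, so it contains elements of arbitrarily large trace. Apply Lemma \ref{entries}.
\end{proof}

\begin{prop}\label{thin}
Suppose that $d(r(t_n),g_nr(t_n))\to0$, where $t_n\to\infty$ and $g_n\ne1$. Then $\{|z|:z\in Z\}=[1,\infty)$. If in addition the axes of the $g_n$ are at distance at least $1$ from $r$, then $Z$ contains the unit circle.
\end{prop}

\begin{proof}
The stabilizer of $o$ is compact. After replacing the $g_n$ by powers, we may therefore assume that $a_{t_n}^{-1}g_na_{t_n}\to I$. Write $a_t^{-1}g_na_t=\exp X_n(t)$, where $X_n(t_n)\to0$ and
$$X_n(t)=\begin{pmatrix}x_n&e^{-t}y_n\\ e^tz_n&-x_n\end{pmatrix}.$$
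Here $z_n\ne0$, since $g_n$ does not fix $\xi$. By discreteness, $\|X_n(t)\|$ is bounded below on each compact interval, uniformly in $n$. Its minimum over $t\ge0$ is thus attained at times $s_n\to\infty$, and there the off-diagonal entries have equal moduli. Along a subsequence,
$$\frac{X_n(s_n)}{\|X_n(s_n)\|}\to X=\begin{pmatrix}x&y\\z&-x\end{pmatrix},\qquad |y|=|z|.$$
Taking powers of $g_n$ shows that $\exp(sX)$ is a limit element for every $s\in\R$. Denote its diagonal entries by $\theta(s)$ and $\theta(-s)$.

Suppose that $y=z=0$. Then the axes of $\exp X_n(s_n)$ converge to the axis of $a_t$, and their translation lengths are positive and tend to $0$. Suitable powers subconverge to a diagonal loxodromic, contrary to Lemma \ref{entries}. So $yz\ne0$.

Put $\mu^2=x^2+yz$. If $|\theta|\equiv1$, then the trace $2\cosh s\mu$ is bounded, so $\mu\in i\R$. Then
$$\theta(s)\theta(-s)=1+yz\,(\sinh(s\mu)/\mu)^2$$
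sweeps out a nondegenerate straight segment (read $s$ for the quotient if $\mu=0$). No such segment lies in the unit circle. Hence $|\theta|$ is not constant, and its values include an interval $[1,1+\epsilon]$. This interval generates the semigroup $[1,\infty)$.

If $x=0$, the axis of $X$ has endpoints $\pm\sqrt{y/z}$ and passes through $o$. The axes of the $g_n$ then come arbitrarily close to $r$. So the additional hypothesis gives $x\ne0$. Since $|\theta|\ge1=\theta(0)$, the number $x=\theta'(0)$ is imaginary. Finally, $e^{sx}=\lim_k\theta(s/k)^k\in Z$ for all $s$.
\end{proof}

\subsection{Proof of Theorem \ref{main1}}\label{summary}

We have $b_{ze_1}=b-2\log|z|$. By Proposition \ref{notclosed}, $b-s\in\ol{Gb}$ for some $s>0$. By Proposition \ref{order}, $b\notin\ol{G(b-s)}$. So $Gb$ is not closed and $\ol{Gb}$ is not minimal. A dense horosphere is not closed either, and $T^1M$ is not minimal because minimizing rays exist. This proves (1). Parts (2) and (4) are Propositions \ref{recur} and \ref{countable}.

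For (3), suppose that $b'^*\le b^*$, and put $s=\inf(b^*-b'^*)\ge0$. Proposition \ref{thin} gives $b-s\in\ol{Gb}$, and Proposition \ref{order}(2) gives $b'\in\ol{G(b-s)}$. The reverse inclusion is Proposition \ref{order}(1). \qed

\section{Building blocks and a fibered example}\label{blocks}

Let $S$ be closed, orientable and of genus at least two. A doubly degenerate representation of $\pi_1S$ has a continuous equivariant Cannon--Thurston map $\iota:\bS^1\to\bS^2$. Two distinct points have the same image exactly when they are ideal vertices of a leaf or complementary polygon of a lifted ending lamination \cite{CT,Mj1,Mj2}. In particular, the fibers of $\iota$ are finite, and a geodesic joining two points of one fiber crosses none of its $\pi_1S$-translates. For the fiber group of a mapping torus, $\iota$ is equivariant under the whole fundamental group. We call the corresponding infinite cyclic cover a {\bf fiber cover}.

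\begin{theorem}\label{model}
For every $\epsilon>0$ there is a fiber cover $N\cong S\times\R$ containing geodesic lines $L_1,\dots,L_k$, each invariant under the deck group $\Z$, such that the following hold.
\begin{enumerate}
\item Every almost minimizing ray in $N$ is asymptotic to a half of some $L_i$.
\item Any two of the $L_i$ are at distance less than $\epsilon$. Each lift of $L_i$ to $\bH^3$ has a point moved less than $\epsilon$ by a nontrivial element of $\pi_1N$ whose axis is at distance more than $1$ from the lift.
\item Each endpoint of a lift of $L_i$ has exactly one preimage under $\iota$.
\end{enumerate}
\end{theorem}

The proof fills this section. Like the examples of Thurston and Bonahon--Otal presented in \cite[Section 2.6]{LM}, it glues blocks and fills their cusps. We use the Dehn filling theorem in the following form (compare \cite[Theorem 2.16]{LM}). Take a hyperbolic 3-manifold of finite volume whose boundary is empty or consists of totally geodesic thrice-punctured spheres. Fill some of its rank two cusps along slopes tending to infinity. Then the filled manifolds are eventually hyperbolic of the same kind, their metrics converge smoothly on compact sets to the original one, and their holonomies converge.

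\subsection{The blocks}

Let $P,Q$ be pants decompositions of a compact surface $Y$ with no common curve. Remove $P\times\{0\}$ and $Q\times\{1\}$ from ${\rm int}(Y)\times[0,1]$. The result $C(P,Q)$ has a complete hyperbolic metric of finite volume whose boundary consists of totally geodesic thrice-punctured spheres \cite{KMS}.

Fix an essential simple curve $\alpha$ separating $S$ into $Y_1$ and $Y_2$, and a block $C(P_i,Q_i)$ over each $Y_i$. Normalize $\alpha$ to act as $z\mapsto z+1$. Its cusp in $C(P_i,Q_i)$ then lifts to the region between two vertical planes, at Euclidean distance $w_i$. If $w_1=w_2$, replace the second block by three alternately reflected copies of itself. After relabeling we have $w_1<w_2$. Let $B$ be the disjoint union of the two blocks, and put $P=P_1\cup P_2$ and $Q=Q_1\cup Q_2$.

Take a block $C(R,\alpha\cup P)$ over $S$, called the {\bf cap}, and place it between levels $-1$ and $0$. Stack $n$ alternately reflected copies of $B$ on top of it, between levels $0$ and $n$. Call the result $W_n$, and let $F_j$ be its totally geodesic surface at level $j$. The cusps of $\alpha$ in all the pieces join into one cusp. Let $\HH$ be a neighborhood of this cusp, bounded by horocycles of a fixed small length.

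\begin{lemma}\label{cap}
$R$ can be chosen so that, for every $n\ge1$, all shortest paths in $W_n$ from $F_{-1}$ to $\HH$ lie in the cap.
\end{lemma}

\begin{proof}
For $n\ge m\ge1$, successive reflections fold $W_n$ onto $W_m$. Folding preserves $\HH$ and the lengths of paths, so it takes shortest paths to shortest paths. It is therefore enough to arrange that the shortest paths in $W_1$ miss $F_0$.

Start with any $R$. A shortest path in $W_3$ is a geodesic orthogonal to $\partial\HH$ and not contained in $F_2$. It could meet $F_2$ only transversally at an interior point, and folding onto $W_2$ would then create a corner. So it misses $F_2$.

Now fill the rank two cusps of $W_2$ by the surgeries that insert high powers of Dehn twists. This turns $W_2$ into a cap, for a new $R$ which still does not contain $\alpha$, and turns $W_3$ into the corresponding $W_1$. As the powers grow, shortest paths subconverge to shortest paths of the old $W_3$. For high powers they miss the top of the new cap.
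\end{proof}

Fix such an $R$. The shortest paths of Lemma \ref{cap} are finite in number and do not depend on $n$. Let $\ell$ be the distance from $F_{-1}$ to $F_n$. These surfaces share no cusp, so $\ell$ is attained by finitely many common perpendiculars.

\begin{lemma}\label{arcs}
For large $n$, each shortest arc from $F_{-1}$ to $F_n$ is homotopic, with sliding endpoints, to a shortest path from $F_{-1}$ to $\HH$ followed by a path in $\HH$ ending on the side of $Y_1$. The endpoints of these arcs on $F_n$ are within $O(1/n)$ of each other, and $\alpha$ displaces them by $O(1/n)$.
\end{lemma}

\begin{proof}
Place a lift of $\HH$ at $\infty$, with the cap in a fixed position. The adjacent lifts of $F_n$ are the planes ${\rm Im}\,z=nw_1+O(1)$ and ${\rm Im}\,z=-nw_2+O(1)$. The lifts of $F_{-1}$ are hemispheres. Those of the largest radius $\rho_0$ correspond to the paths of Lemma \ref{cap}. If a hemisphere has radius $\rho$ and its center is at Euclidean distance $x>\rho$ from a vertical plane, its distance from that plane is ${\rm arccosh}(x/\rho)$. Hence $e^\ell=O(n)$.

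Choose a smooth function on $B$ that is $0$ on the bottom, $1$ on the top, linear in ${\rm Im}\,z$ on $\HH$, and constant far out in each other cusp. Extend it by reflections, and by $0$ on the cap, to a function $h$ on $W_n$ equal to $j$ on $F_j$ for $j\geq 0$. Then $|\nabla h|\le K_0e^{d}$, where $d$ is the depth in $\HH$ (zero outside $\HH$) and $K_0$ is independent of $n$.

Parametrize a shortest arc by length, and let $s_0$ be the last time at which $d=0$. Since $d$ is 1-Lipschitz,
$$n\le K_0\int_0^\ell e^{d(s)}\,ds\le K_0\bigl(2e^{s_0/2}+e^{\ell-s_0}\bigr).$$
The first term is $O(\sqrt n)$, so $s_0=O(1)$. The same estimate bounds $h$ up to time $s_0$, so this initial segment lies in a compact set independent of $n$. It follows that the arc starts on one of a fixed finite set of hemispheres, up to $z\mapsto z+1$, and ends on one of the two vertical planes. Thus $\cosh\ell=(nw_i+O(1))/\rho$. For large $n$, minimality forces $\rho=\rho_0$ and $i=1$. The endpoint on the vertical plane has Euclidean height $nw_1+O(1)$, which gives the last assertion.
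\end{proof}

\subsection{Filling the cusps}

Let $X$ be the double of $W_n$. It is the complement in $S\times\R/(2n+2)\Z$ of the annulus $\alpha\times[0,2n]$ and of finitely many level curves. The shortest arcs are embedded and disjoint, since otherwise one could be shortened. Their doubles are disjoint simple closed geodesics $\sigma_1,\dots,\sigma_k$.

Cut $S\times\R/(2n+2)\Z$ along each level that carries removed curves, and reglue by the $p$-th power of the left Dehn twists in those curves. At level $0$, also insert the $p$-th power of the \emph{right} twist in $\alpha$. The resulting mapping torus $X_p$ is a Dehn filling of $X$, along slopes tending to infinity with $p$. So $X_p$ is hyperbolic for large $p$, and it has closed geodesics $\sigma_i^p$ converging to the $\sigma_i$. Let $N$ be its fiber cover. Each $\sigma_i^p$ has degree one over the circle, so its preimage $L_i\subset N$ is a line.

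Theorem \ref{model}(2) follows from Lemma \ref{arcs} by taking first $n$ and then $p$ large. For the assertion on axes, note that the holonomy of $\alpha$ converges to a parabolic whose fixed point is not an endpoint of the lifted $\sigma_i$.

\begin{proof}[Proof of Theorem \ref{model}(1)]
Fix $n$. Cross-sectional tori of the cusps of $X$ lift homeomorphically to $N$, with diameters bounded independently of $p$. By Lemma \ref{inf}, the late visits of an almost minimizing ray to the solid tori they bound have uniformly bounded length. Hence there is a compact $K\subset X$ such that, for large $p$, every such ray eventually projects into $K$.

Let $d_0,d_1$ be the distances to $F_{-1}$ and $F_n$ in $W_n$. Define $\tau:X\to\R/2\ell\Z$ to be $\ell d_0/(d_0+d_1)$ on $W_n$, and its negative on the mirror copy. Its local Lipschitz constant is at most $\ell/(d_0+d_1)$. This is at most $1$, with equality only on $\Sigma=\bigcup\sigma_i$. Write $\Sigma_\delta$ for the $\delta$-neighborhood of $\Sigma$. On $K\setminus\Sigma_\delta$ the constant is at most $1-\kappa(\delta)$, for some $\kappa(\delta)\in(0,1)$. Fix $\delta$ so that $\Sigma_{2\delta}$ is a union of disjoint solid tori, and put $\delta'=\delta\kappa(\delta)/20$.

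Let $\len_p$ denote length in $X_p$, and put $\mu_p=\min_i\len_p(\sigma_i^p)/2\ell$. Then $\mu_p\to1$. For a path $\zeta$ in $K$ define
$$\Delta(\zeta)=\len(\zeta)-\int_\zeta d\tau,\qquad \Delta_p(\zeta)=\len_p(\zeta)-\mu_p\int_\zeta d\tau .$$
Consider an almost minimizing ray over $K$ that exits the positive end; for the negative end, change the sign of $\tau$. Comparison with a path along the shortest $\sigma_i^p$ shows that $\Delta_p$ is bounded above on its initial segments.

If $\zeta$ misses $\Sigma_{\delta'}$, then $\Delta(\zeta)\ge\kappa(\delta')\len(\zeta)$. For large $p$ this gives $\Delta_p(\zeta)\ge\Delta(\zeta)/2$. So the ray returns to $\Sigma_{\delta'}$ at arbitrarily late times. Call a maximal subsegment outside $\Sigma_{\delta'}$ an {\bf excursion} if it leaves $\Sigma_{2\delta}$. An excursion between two returns has length at least $2\delta$ outside $\Sigma_\delta$. So it has $\Delta_p\ge\delta\kappa(\delta)=20\delta'$.

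The segment $\zeta$ between consecutive excursions stays in one solid torus. Its endpoints are joined to $\sigma_i^p$ by paths of length at most $2\delta'$, and sliding along these paths homotopes $\zeta$ to a geodesic segment $\zeta'$ running along $\sigma_i^p$. Full turns around $\sigma_i^p$ have $\Delta_p\ge0$, and the remainder has bounded length. So $\Delta_p(\zeta')\ge-o(1)$ as $p\to\infty$, uniformly in $\zeta'$. The lengths of $\zeta$ and $\zeta'$ differ by at most $4\delta'$, and so do their integrals of $d\tau$. Hence $\Delta_p(\zeta)\ge-10\delta'$ for large $p$.

There are therefore only finitely many excursions. The ray eventually stays in a solid torus around one $\sigma_i^p$, and so is asymptotic to it.
\end{proof}

\subsection{The action on the circle}

We need the monotonicity of lifted twists, which goes back to Nielsen and Thurston (see \cite{SW}). Realize all curves as geodesics for a hyperbolic metric on $S$. Given a multicurve, let $\Omega$ be a component of the complement of its preimage in $\bH^2$. Let $D$ be the lift of the left multitwist that is the identity on $\Omega$, away from thin collars. It fixes the ideal points of $\Omega$. The other points of $\bS^1$ form open arcs, the {\bf gaps} of $\Omega$.

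Let $a$ be the generator of the stabilizer of a gap that moves its points counterclockwise. Then $a^{-1}D$ is the lift fixing the adjacent component, so it commutes with $a$ and has fixed points in the gap. In the counterclockwise order on the gap we get
\begin{equation}\label{twist}
a^{j-1}<D^j<a^{j+1}\qquad(j\in\Z).
\end{equation}

\begin{proof}[Proof of Theorem \ref{model}(3)]
By Lemmas \ref{cap} and \ref{arcs}, $\sigma_i$ is homotopic to the double of the following path. It crosses the cap from a point $(y,-1)$ to a point $(x,0)$ with $x$ close to $\alpha$, and then follows $\{x\}\times[0,n]$. The part in the cap determines lifts $\tilde x,\tilde y\in\bH^2$. Let $\tilde\alpha$ be the lift of $\alpha$ next to $\tilde x$, and let $\Omega$ be the component of the complement of the lifts of $R$ that contains $\tilde y$. Up to $\pi_1S$, the pair $(\tilde\alpha,\Omega)$ belongs to a finite set independent of $n$ and $p$.

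The loop crosses the levels from $0$ to $2n$ at $\tilde x$, and crosses level $2n+1$ at $\tilde y$. Up to conjugation and inversion, it therefore acts on $\bS^1$ as
$$\Phi=AH,\qquad A=D_R^p,\qquad H=T^{-p}D_m^p\cdots D_1^p.$$
Here $D_R$ is the lift fixing $\tilde y$ of the left twist in $R$. The maps $T,D_1,\dots,D_m$ are the lifts fixing $\tilde x$ of the left twists in $\alpha$ and in the other successive multicurves. The $D_j$ include $D_P$ and $D_Q$ alternately, at least $n$ times each.

Let $J$ be the open arc of $\bS^1$ on the side of $\tilde\alpha$ containing $\tilde x$, and let $J'$ be the opposite arc. Label the endpoints so that $J$ runs counterclockwise from $c^-$ to $c^+$. Let $c$ be the generator of the stabilizer of $\tilde\alpha$ that attracts to $c^+$. Both $T$ and the $D_j$ commute with $c$.

\smallskip
\noindent{\bf The factor $A$.}
Since $\alpha$ crosses $R$, the points $c^\pm$ lie in gaps of $\Omega$. Let $q^+$ be the counterclockwise end of the gap containing $c^+$, and $q^-$ the clockwise end of the gap containing $c^-$. If these gaps differ, both $q^\pm$ lie in $J'$. If they agree, $q^+$ and $q^-$ are joined by the complement of the gap, which misses $c^\pm$. In either case $q^\pm$ lie in the same arc $J_0\in\{J,J'\}$.

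Choose a compact arc $V\subset J_0$ containing $q^\pm$ in its interior. Choose disjoint compact arc neighborhoods $U^\pm$ of $c^\pm$, lying inside the gaps and disjoint from $V\cup c^{-1}V$. These choices do not depend on $n$. By \eqref{twist}, for large $p$,
\begin{equation}\label{Aeq}
A(U^+)\subset V,\qquad A^{-1}(U^-)\subset V.
\end{equation}

\smallskip
\noindent{\bf The factor $H$.}
Since $P_1\cup Q_1$ fills $Y_1$, every ray from $\tilde x$ to a point of $J$ crosses a lift of $P$ or $Q$. By \eqref{twist}, $D_QD_P$ moves every point of $J$ strictly towards $c^+$, and no $D_j$ moves a point of $J$ backwards. The map $T$ has fixed points in $J$, so $H\ge c^{-1}(D_QD_P)^n$ on $J$.

The arc $J'$ is a gap for $T$, and each $D_j$ has fixed points in it. So $H$ moves each point of $J'$ at least as far towards $c^+$ as $c^{\,p-1-m}$ does. Taking first $n$ and then $p$ large, we obtain
\begin{equation}\label{Heq}
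H(\bS^1\setminus U^-)\subset U^+ .
\end{equation}

\smallskip
\noindent{\bf Periodic points.}
Put $V'=H^{-1}(V)\subset U^-\cap J_0$. By \eqref{Aeq} and \eqref{Heq},
$$\Phi(\bS^1\setminus U^-)\subset V,\qquad\Phi^{-1}(U^-)\subset V'.$$
So each of $V$ and $V'$ contains a fixed point of $\Phi$, and every periodic point lies in $V\cup V'$. For $z'\in V'$ and $z\in V$, the points $z',cz',z,cz$ occur in this order along $J_0$. The geodesic $(z',z)$ thus crosses its translate by $c$, and so $\iota(z')\ne\iota(z)$.

On $\bS^2$, $\Phi$ acts as a loxodromic whose fixed points are the endpoints of a lift of $L_i$. The fibers over these two points are finite and invariant, so they consist of periodic points. They contain all the fixed points of $\Phi$ on $\bS^1$. Hence one of these fibers lies in $V$ and the other in $V'$.

Suppose that one of them contains two points. The subarc of $V$ or $V'$ between these points is invariant under a power of $\Phi$. Its image is a compact set which is invariant under a loxodromic and misses one of its fixed points. So the image is a single point. This contradicts the finiteness of fibers.
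\end{proof}

\begin{remark}\label{nonrec}
{\rm By (1) and (3), the manifold $N$ satisfies $\Lambda_H^c\cap\Lambda_m=\emptyset$. Moreover $\Lambda_H^c$ is countable. By Proposition \ref{recur}(4), the non-dense horospheres of $N$ are not recurrent. Their closures therefore do not have the form of Theorem \ref{main2}(2).}
\end{remark}

\section{Typical ends}\label{typical}

Write $M(\lambda^-,\lambda^+)$ for the doubly degenerate manifold with ending laminations $\lambda^\pm$. We use the following results.

\begin{enumerate}
\item[(A)] The ending laminations give a homeomorphism from the space of doubly degenerate representations of $\pi_1S$, up to conjugacy, onto the space of pairs of distinct ending laminations \cite[Theorem 6.5]{LS}. Convergence in this space is strong, that is, both algebraic and geometric \cite{Ca}.
\item[(B)] The Teichm\"uller flow is ergodic \cite{Ma}. Hence for almost every $(\lambda^-,\lambda^+)$, both half-orbits of the associated quadratic differential are dense in the moduli space of unit area quadratic differentials.
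\item[(C)] In manifolds without parabolics, degenerate ends with the same ending lamination have bilipschitz homeomorphic neighborhoods. For incompressible ends this is proved in \cite{BCM}. For compressible ends we rely on the reduction outlined in \cite[Appendix]{Mj3}; that case is used only to include such ends in Theorem \ref{main2}.
\end{enumerate}

\subsection{Fiber covers as geometric limits}

\begin{defn}
A fiber cover $N$ {\bf appears} in an end $E$ of $M$ if there are points $x_j$ exiting $E$ and a constant $D$ such that $(M,x_j)$ converges geometrically to $N$, and every proper path exiting $E$ passes within $D$ of $x_j$ for all large $j$.
\end{defn}

\begin{lemma}\label{appear}
For almost every $(\lambda^-,\lambda^+)$, every fiber cover $N\cong S\times\R$ appears in both ends of $M(\lambda^-,\lambda^+)$. After changes of marking, the convergence is strong.
\end{lemma}

\begin{proof}
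Let the pair be as in (B), and consider the positive end. At some times $t_j\to+\infty$, the orbit converges modulo mapping classes to the differential on the axis of the monodromy of $N$. By (A), the correspondingly remarked manifolds converge strongly to $N$, with some base points $x_j$.

A fixed simple closed curve of $N$ gives simple curves on $S$ whose geodesics in $M$ stay within a bounded distance of $x_j$. Their flat lengths at time $t_j$ are bounded, so their intersection numbers with $\lambda^+$ tend to $0$. The curves therefore converge to $\lambda^+$, and the $x_j$ exit the positive end. Finally, a level surface of $N$ gives embedded incompressible surfaces within a bounded distance of $x_j$, and these separate the two ends.
\end{proof}

Call $\lambda^+$ {\bf typical} if the conclusion of Lemma \ref{appear} holds for some $\lambda^-$. By Fubini's theorem, almost every lamination is typical.

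\begin{lemma}\label{appear2}
If an end $E$ has typical ending lamination, every fiber cover with fiber $\partial E$ appears in $E$.
\end{lemma}

\begin{proof}
Transport the points $x_j$ to $E$ by (C). The condition on proper paths is preserved. A subsequence of the pointed manifolds converges to a hyperbolic manifold bilipschitz homeomorphic to $N$. By Sullivan's rigidity theorem \cite{Su}, this limit is isometric to $N$.
\end{proof}

Suppose that $N$ appears in $E$ and that $\gamma$ is an almost minimizing ray exiting $E$. Choose $t_j$ with $d(\gamma(t_j),x_j)\le D$. A subsequence of the maps $t\mapsto\gamma(t_j+t)$ converges to a complete geodesic of $N$, which we call a {\bf limit line} of $\gamma$. By Lemma \ref{inf}, all its segments are minimizing. Since $N$ is quasi-isometric to $\R$, a limit line joins the two ends of $N$.

\subsection{Proof of Theorem \ref{main2}}

Fix $\epsilon>0$, and let $N$ be given by Theorem \ref{model}. Take two almost minimizing rays $\gamma,\gamma'$ exiting $E$, with limit lines $L,L'$ along a common subsequence. Towards the positive end of $N$, these lines are asymptotic to some $L_i$ and $L_{i'}$. By periodicity, $L$ and $L'$ are at distance less than $\epsilon$.

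Since $\epsilon$ is arbitrary, $d(\gamma(s_n),\gamma'(s'_n))\to0$ for some $s_n,s_n'\to\infty$. Now
$$\beta_\gamma(x)-\beta_\gamma(y)=\lim_n\bigl(d(y,\gamma(s_n))-d(x,\gamma(s_n))\bigr),$$
and likewise for $\gamma'$. So $\beta_\gamma-\beta_{\gamma'}$ is constant.

The second property in Theorem \ref{model}(2) is an open condition on a pair consisting of a geodesic and an isometry. By periodicity it passes from $L_i$ to $L$. By geometric convergence it passes from $L$ to $\gamma$, at arbitrarily late times. Letting $\epsilon\to0$, we obtain both hypotheses of Proposition \ref{thin}. In particular $\gamma$ is thin, and (1) is proved.

By Lemma \ref{inf}, $B_E(w)=\inf(\beta_E-\beta_w)$ and $\beta_\gamma=\beta_E-B_E(\dot\gamma(0))$. So (2) follows from Theorem \ref{main1}(3).

Horospherical orbit closures in the frame bundle $G\backslash{\rm PSL}_2(\C)$ correspond to $G$-orbit closures in $(\C^2\setminus\{0\})/\pm1$. Since $Z$ contains the unit circle, $\ol{Ge_1}$ is invariant under unit scalars. It is thus the full preimage of $\ol{Gb}$, which is (3).

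A frame whose ray is not almost minimizing has a dense horospherical orbit \cite[Corollary 3.2]{MSc}. Every end contains a minimizing ray, and the sets $\{B_E\ge t\}$ are translates of one another by the flow. The function $\beta_E$ is bounded above outside $E$, so every ray starting in one of these sets exits $E$. Different ends therefore give different closures, and the count $k+1$ follows. \qed

\section{Horospherical and multiple limit points}\label{limitset}

\subsection{Disjointness for almost every surface group}

We use the theorem of Mj and Series \cite{MS} that Cannon--Thurston maps converge uniformly when closed surface groups without parabolics converge strongly to a group without parabolics.

\begin{proof}[Proof of Theorem \ref{main3}(2)]
The fibered example is Remark \ref{nonrec}. Let $M$ be as in Lemma \ref{appear} and $N$ as in Theorem \ref{model}, with Cannon--Thurston maps $\iota$ and $\iota_N$. Let $\gamma$ be an almost minimizing ray in $M$, with lift $r$ and endpoint $\xi$.

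Apply Lemma \ref{appear} to the end that $\gamma$ exits. We get isometries $k_j$, and homeomorphisms $\phi_j$ of $\bS^1$ induced by the changes of marking, such that
$$\iota_j=k_j\circ\iota\circ\phi_j\longrightarrow\iota_N\quad\text{uniformly}.$$
Composing $k_j$ with an element of $G$, and $\phi_j$ with its inverse, does not change $\iota_j$. So we may assume that the maps $t\mapsto k_jr(t_j+t)$ converge to a lift of a limit line. Its endpoints are $\eta^-=\lim k_jr(0)$ and $\eta^+=\lim k_j\xi$.

By Theorem \ref{model}, $\eta^+$ has a single preimage under $\iota_N$. Choose a compact arc neighborhood $I$ of this preimage with $\eta^-\notin\iota_N(I)$. For large $j$ we have $\iota_j^{-1}(k_j\xi)\subset I$, and $\iota_j(I)$ avoids a fixed neighborhood of $\eta^-$. So the visual diameter of $\iota_j(I)$, seen from $k_jr(0)$, tends to $0$.

The arcs $I_j=\phi_j(I)$ thus contain $\iota^{-1}(\xi)$, and the diameter of $\iota(I_j)$ tends to $0$. If $\xi$ had two preimages, one of the two arcs between them would lie in infinitely many $I_j$, and $\iota$ would be constant on it. Fibers are finite, so $\xi\notin\Lambda_m$.
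\end{proof}

\begin{remark}
{\rm The argument for $\Lambda_H^c\subset\Lambda_m$ in \cite[Proposition 3.10]{LM} uses a quadrilateral formed by lifts of two freely homotopic loops and two lifts of one almost minimizing segment. The quadrilateral closes up only if that segment is homotopic to the track of a free homotopy between the loops. This need not be the case.}
\end{remark}

\subsection{Some multiple points are always horospherical}

Call a complete geodesic {\bf calibrated} by a 1-Lipschitz function $u$ if $u$ increases along it at unit speed. The next lemma is in the spirit of Zeghib's theorem on geodesic foliations of closed hyperbolic 3-manifolds \cite{Ze}.

\begin{lemma}\label{nofol}
Let $\bH^3/\Gamma$ be a manifold with injectivity radius bounded above, and let $u$ be a $\Gamma$-invariant 1-Lipschitz function. Then some point of $\bH^3$ lies on no calibrated geodesic.
\end{lemma}

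\begin{proof}
Suppose otherwise. The calibrated geodesic through a point gives $b^\pm\in\BB$ with $b^+\le u\le-b^-$ and with equality at that point. Hence $u$ is $C^{1,1}$, and the calibrated geodesics are its gradient lines. Almost everywhere, the Hessian annihilates $\nabla u$ and has eigenvalues $-1\le k_1\le k_2\le1$ on $\nabla u^\perp$. The corresponding Jacobi fields have lengths $\cosh t+k_i\sinh t$. So the locally Lipschitz map sending a point to the forward endpoint of its gradient line has rank two wherever $k_1>-1$.

Suppose that $k_1>-1$ on a set of positive measure. By the coarea formula, the forward endpoints of the calibrated geodesics through some bounded set have positive area. Among them choose a Lebesgue density point fixed by no nontrivial element of $\Gamma$. The geodesic towards it lies in the thick part at arbitrarily late times. Pass to a geometric limit $(\Gamma',u')$ based at these points, normalizing $u$ by constants.

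In the limit the bounded set shrinks to a point $\eta\in\bS^2$. By the density property, every geodesic issuing from $\eta$ is calibrated by $u'$. So $-u'$ is a Busemann function centered at $\eta$, and $\Gamma'$ fixes $\eta$. This contradicts the upper bound on the injectivity radius.

Thus $k_1=-1$ almost everywhere, and by symmetry $k_2=1$. So $u$ is harmonic, hence smooth, and its level surfaces are minimal with principal curvatures $\pm1$. Their Hopf differentials are holomorphic and have constant nonzero norm, so these surfaces are flat. But the Gauss equation gives curvature $-2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}(1)]
Let $S$ bound an incompressible end. Let $\mathcal L$ be the space of lifts to $\bH^2$ of the leaves of its ending lamination. This space is locally compact, and $\pi_1S$ acts minimally on it. The Cannon--Thurston map sends the ideal vertices of each leaf or complementary polygon to one point \cite{Mj3}. This defines a continuous equivariant map $e:\bH^2\to\Lambda_m$, constant on leaves and on polygons.

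Suppose that $\Lambda_m\subset\Lambda_H^c$. For $y\in\bH^2$, let $b_y\in\BB$ be centered at $e(y)$ and normalized by $b_y^*(o)=0$. Then $b_{gy}=gb_y$. Write $b_l$ for its value on a leaf $l$.

The function $l\mapsto b_l(o)$ equals $\inf_{g\in G}(b_l(o)-b_l(go))$, and each term of the infimum is continuous in $l$. So this function is upper semicontinuous and has a point of continuity. Its oscillation at a point is $\pi_1S$-invariant, because $b_{gl}(o)-b_l(o)$ is continuous in $l$. The set where the oscillation is less than a given $\epsilon>0$ is therefore open, invariant and nonempty. By minimality it is all of $\mathcal L$. Hence $l\mapsto b_l$ is continuous, and so is $y\mapsto b_y$. For each $x\in\bH^3$, the function $l\mapsto b_l^*(x)$ is invariant and lower semicontinuous, hence constant. So all the $b_y^*$ equal one function $\beta$.

Let $r_y$ be the ray to $e(y)$ from the image of $y$ under the lifted inclusion of $S$. The differences $\beta(r_y(t))-b_y(r_y(t))$ descend to continuous functions on $S$. They decrease to $0$ by Lemma \ref{inf}, and they do so uniformly by Dini's theorem. In particular $\beta(r_y(t))=t+O(1)$, so the rays define a proper map $S\times[0,\infty)\to M$.

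For large $t$, this map sends $S\times[t,\infty)$ into one end $E'$. It is injective on fundamental groups, so the induced map $S\to\partial E'$ has nonzero degree. Hence the rays cover all of $E'$ outside a compact set.

Take a geometric limit of $M$ along points exiting $E'$ in the thick part, and let $u$ be a limit of $\beta$ normalized by constants. By the uniform convergence above, every point of the limit lies on a geodesic calibrated by $u$. This contradicts Lemma \ref{nofol}.
\end{proof}

\section{Counterexample: thick rays with recurrent horospheres}

One might try to repair \cite[Theorem 1.1]{LM} by replacing ``properly embedded'' with ``not recurrent''. This also fails.

\begin{theorem}\label{thickex}
There is a doubly degenerate manifold of bounded geometry in which every horosphere is recurrent.
\end{theorem}

\subsection{Two monodromies}

Take a hyperbolic once-punctured torus bundle. Consider the four-sheeted cover of its fiber in which the two generators act as $(1234)$ and $(12)$. Their commutator is a 3-cycle, so the cover has two punctures, of degrees $3$ and $1$. A power of the monodromy lifts to a map $\phi$ fixing both punctures.

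Fill the cusps of the mapping torus of $\phi$ along the fiber slopes, with cone angle $2\pi/m$. The result fibers with fiber an orbifold $\mathcal O$ having two cone points $x_1,x_2$ of order $m$. For large $m$ it is hyperbolic. The squared normalized lengths of the two slopes have ratio $3$. By \cite{NZ}, the lengths of the singular circles satisfy $\ell_1,\ell_2\to0$ and $\ell_1/\ell_2\to1/3$ as $m\to\infty$.

As in Rudd's examples \cite{Ru}, the shorter core attracts all almost minimizing rays. To see this, use the form $dz/\ell_i$ on the tube about the $i$-th singular circle, where $z$ is the coordinate along the core. At distance $s$ from the core its norm is $1/(\ell_i\cosh s)$. Near the boundaries of the tubes these forms converge to linear forms on the cusps. They therefore extend to a closed form $\omega$ representing the fibration, with norm bounded independently of $m$ outside the tubes.

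Fix $m$ so large that $|\omega|$ attains its maximum $1/\ell_1$ only on the first singular circle. Comparison with this circle shows that $\int(1-\ell_1|\omega|)\,dt<\infty$ along each almost minimizing ray of the fiber cover. So each such ray is asymptotic to the singular line over $x_1$.

Let $\psi$ be the conjugate of $\phi$ by an orientation-preserving homeomorphism exchanging $x_1$ and $x_2$. For $\psi$, the rays are asymptotic to the singular line over $x_2$. In particular, $\phi$ and $\psi$ have no common nontrivial power.

Let $S\to\mathcal O$ be a finite characteristic cover by a closed surface. Passing to a subgroup of finite index does not change $\Lambda_H$. So in the fiber covers for the lifts of $\phi$ and $\psi$, almost minimizing rays end at fixed points of elliptic elements of $\pi_1\mathcal O$. These elements are of type $x_1$ for $\phi$ and of type $x_2$ for $\psi$.

\begin{remark}\label{inclusion}
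{\rm An elliptic element of $\pi_1\mathcal O$ has no fixed point on $\bS^1$, and it preserves the fiber of $\iota$ over each of its fixed points on $\bS^2$. So these two fiber covers satisfy $\Lambda_H^c\subset\Lambda_m$.}
\end{remark}

\subsection{Alternating the monodromies}

\begin{proof}[Proof of Theorem \ref{thickex}]
After passing to powers, the lifts of $\phi$ and $\psi$ to $S$ commute with the deck group and freely generate a convex cocompact group \cite{FM}. The two ends of the word
$$\cdots\psi^3\phi^3\psi^2\phi^2\psi\phi\cdot\phi\psi\phi^2\psi^2\phi^3\psi^3\cdots$$
determine laminations $\lambda^\pm$ joined by a cobounded Teichm\"uller geodesic. Hence $M=M(\lambda^-,\lambda^+)$ has bounded geometry \cite{Mi,Ra}. The laminations are invariant under the deck group. By the Ending Lamination Theorem \cite{BCM}, $G$ has finite index in a Kleinian group $\hat G\cong\pi_1\mathcal O$.

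Shift the word to the middles of longer and longer syllables. By (A), as in Lemma \ref{appear}, both fiber covers appear in both ends of $M$. The convergence of representations extends to $\pi_1\mathcal O$, because each of its elements is determined by its action on the attracting fixed points of three elements of $\pi_1S$.

Let $\gamma$ be almost minimizing in $M$. Its limit lines are asymptotic to elliptic axes. So elliptic elements of $\hat G$ of each of the two types move $r(t)$ arbitrarily little at arbitrarily late times. If finitely many elements sufficed for this, $\xi$ would be an endpoint of axes of both types. A commutator would then be parabolic, which is impossible.

There are thus distinct $h_n\in\hat G$ and increasing times $t_n\to\infty$ with $d(h_nr(t_n),r(t_n))\to0$. We may take the $h_n$ in one coset of $G$. Then $g_n=h_{n+1}^{-1}h_n$ lies in $G\setminus\{1\}$, and
$$d(g_nr(t_n),r(t_{n+1}))\le t_{n+1}-t_n+o(1).$$
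So $b(g_nr(t_n))\ge t_n-o(1)$, and $W^{ss}(\gamma)$ is recurrent by Proposition \ref{recur}. All other horospheres are dense, hence recurrent.
\end{proof}

\end{document}
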